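# How many Heun equations have a given monodromy?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xia, Xu and Zhao showed that the accessory parameters of the Heun equations with prescribed exponents and monodromy form a discrete set, given by poles of a Painlevé VI solution. We determine the size of this set for arbitrary complex exponents. We prove a counting law with an explicit constant, an angular distribution and a power-saving error term. For every monodromy with infinite braid orbit we decide exactly when the set is empty. As a consequence, we count the poles of Painlevé VI transcendents on the whole universal cover and classify the transcendents without poles.

## 1. Introduction

### 1.1. Setting

Fix the exponent differences $\theta=(\theta_0,\theta_1,\theta_2,\theta_3)\in\mathbb C^4$ of Heun's equation at its singular points $(X_0,X_1,X_2,X_3)=(\infty,0,1,a)$. The remaining parameters are the accessory parameters $(a,q)$. We use the normal form, which has no first-derivative term. Its monodromy lies in $SL_2(\mathbb C)$ and has local traces $-2\cos\pi\theta_k$.

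To compare monodromies at different $a$, we pass to the universal cover $\mathbb H=\{\operatorname{Im}\tau>0\}$ of $\mathbb C\setminus\{0,1\}$. Put
$$\Lambda=\mathbb Z+\tau\mathbb Z,\qquad(\omega_0,\dots,\omega_3)=\Big(0,\frac12,\frac\tau2,\frac{1+\tau}2\Big),\qquad X(z)=\frac{\wp(z)-\wp(\omega_1)}{\wp(\omega_2)-\wp(\omega_1)},$$
and $a=X(\omega_3)$. The substitution $w=\psi\sqrt{X'(z)}$ turns Heun's equation into
$$\psi''=\Big(\sum_k(\theta_k^2-\tfrac14)\wp(z+\omega_k)+B\Big)\psi,\tag{1}$$
where $B$ is a nonconstant affine function of $q$.

The map $(r,s)\mapsto X(r+s\tau)$ identifies the fixed four-punctured sphere $P=(\mathbb R^2\setminus\frac12\mathbb Z^2)/(\mathbb Z^2\rtimes\{\pm1\})$ with $\mathbb C\setminus\{0,1,a\}$. Let $\rho:\pi_1(P)\to SL_2(\mathbb C)$ have local traces $-2\cos\pi\theta_k$. Its **isomonodromy set** is
$$\mathcal Z=\mathcal Z(\theta,\rho)=\{(\tau,B):\text{the monodromy of (1) is conjugate to }\rho\}.$$
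We call $\rho$ *nondegenerate* if it is irreducible and no local monodromy is $\pm I$. In that case $\tau$ determines $B$ (Proposition 1), and we regard $\mathcal Z$ as a subset of $\mathbb H$.

A primitive vector $n\in\mathbb Z^2$ defines a simple closed curve $\gamma_n\subset P$, the image of a line parallel to $n$. Put $t(n)=\operatorname{tr}\rho(\gamma_n)$. For a basis $n,n'$ of $\mathbb Z^2$, the traces $(t_1,t_2,t_3)=(t(n),t(n'),t(n+n'))$ satisfy the Fricke relations
$$t_1^2+t_2^2+t_3^2+t_1t_2t_3=c_1t_1+c_2t_2+c_3t_3+c_4,\tag{2}$$
$$t(n+n')+t(n-n')=c_3-t(n)t(n').\tag{3}$$
The $c_i$ depend only on $\theta$ and on the basis modulo 2.

Let $\chi$ be the point of the cubic surface (2) given by the standard basis. Changes of marking in $\Gamma(2)$ act on this surface, and the orbit of $\chi$ is the *braid orbit* of $\rho$. Degenerate representations correspond exactly to the singular points of the surface, and these are fixed points. See [CL] for these facts.

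We call $\rho$ *bounded* if $\sup_n|t(n)|<\infty$, that is, if its braid orbit is bounded. Boundedness is exceptional: a bounded orbit with more than four points forces all $c_i$ and all $t(n)$ to be real [CL, Theorem C].

### 1.2. Previous results

Theorem 7 of Xia, Xu and Zhao [XXZ] says that the isomonodromy set of a given Heun equation is discrete, and identifies it with poles of a Painlevé VI solution. See also Dubrovin and Kapaev [DK]. It does not say how large the set is, or which $\rho$ occur. The strongest results I know on these two questions are the following.

- **Local results.** Guzzetti [Guz] and Heu, Joshi and Radnović [HJR] study poles accumulating at one fixed singular point of Painlevé VI.
- **Special parameters.** Brezhnev [Br] describes the poles globally in the explicitly solvable Picard–Hitchin case. Chen, Kuo and Lin [CKL2] classify the pole-free solutions of $\mathrm{PVI}(\frac98,-\frac18,\frac18,\frac38)$.
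- **Four omitted values.** Eremenko, Gabrielov and Hinkkanen [EGH] classify, for all parameters, the solutions that omit $0,1,a,\infty$ simultaneously.
- **Exponents not prescribed.** Gupta [Gup] and Faraco and Gupta [FG] characterize the monodromies of Schwarzian equations with regular singularities, and [FG] shows that the nonempty fibres are infinite. There the exponents may be shifted by integers, so these results do not determine $\mathcal Z(\theta,\rho)$ for a given $\theta$.

### 1.3. New results

Let $\ell(n)\ge0$ be the logarithm of the spectral radius of $\rho(\gamma_n)$. The word length of $\gamma_n$ is $O(|n|)$, so
$$L(\xi)=\limsup_{\epsilon\to0^+,\ \epsilon n\to\xi}\epsilon\,\ell(n)\qquad(\xi\in\mathbb R^2,\ n\text{ primitive})$$
is finite. The function $L$ is even, positively homogeneous and upper semicontinuous.

For $\xi=(r,s)$ put $|\xi|_\tau=|r+s\tau|/\sqrt{\operatorname{Im}\tau}$. Fix $\tau_0\in\mathbb H$ and use hyperbolic polar coordinates $(R,\varphi)$ about $\tau_0$, in curvature $-1$. Let $\pm\xi_\varphi$ be the vectors $(r,s)$ with $|\xi_\varphi|_{\tau_0}=1$ such that the ray with angle $\varphi$ ends at $-r/s$. Put $L_*=\max_\varphi L(\xi_\varphi)$.

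Let $N(R)$ be the number of points of $\mathcal Z$ at distance less than $R$ from $\tau_0$. Let $N(R,I)$ count those among them whose angle lies in an arc $I$.

**Theorem A.** *Let $\theta\in\mathbb C^4$ and let $\rho$ be nondegenerate.*

1. *For all $R>0$,*
$$N(R)=\frac{\sinh^2R}{4\pi^2}\int_0^{2\pi}L(\xi_\varphi)^2\,d\varphi+O\big((1+R)e^R+L_*e^{3R/2}\big).$$
*The implied constant depends only on $\theta$ and $\tau_0$.*
2. *For fixed $\rho$ and every arc $I$, as $R\to\infty$,*
$$N(R,I)=\frac{e^{2R}}{16\pi^2}\int_IL(\xi_\varphi)^2\,d\varphi+O(e^{3R/2}).$$
3. *If $\rho$ is unbounded, the integral is positive for every open arc. In particular $\mathcal Z$ accumulates at every point of $\partial\mathbb H$. If $\rho$ is bounded, then $L\equiv0$ and $N(R)=O(Re^R)$.*

Let $\Pi$ be the regular 24-cell
$$\Pi=\Big\{\theta\in\mathbb R^4:\ \max_k|\theta_k|\le1,\ \ \sum_k|\theta_k|\le2\Big\}.$$

**Theorem B.** *Suppose that $\rho$ has infinite braid orbit. Then $\mathcal Z(\theta,\rho)$ is empty if and only if $\rho$ is bounded and $\theta\in\Pi$. In every other case it is infinite.*

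Write the parameters of Painlevé VI as $(\alpha,\beta,\gamma,\delta)=\frac12(\nu_0^2,-\nu_1^2,\nu_2^2,1-\nu_3^2)$. By a *transcendent* we mean a solution whose monodromy has infinite braid orbit. The other solutions are algebraic or of Riccati type; see [CL].

**Corollary C.** *Let $y$ be a Painlevé VI transcendent, regarded as a meromorphic function on $\mathbb H$. The number of its poles within distance $R$ of $\tau_0$, counted with multiplicity, is*
$$\frac{\sinh^2R}{2\pi^2}\int_0^{2\pi}L(\xi_\varphi)^2\,d\varphi+O(e^{3R/2}).$$
*It has no poles if and only if its monodromy is bounded, $\nu_0=0$, and $\nu_1,\nu_2,\nu_3$ are real with $|\nu_1|+|\nu_2|+|\nu_3|\le1$. Otherwise it has infinitely many.*

We do not treat the confluent Heun equations. For nondegenerate $\rho$ with finite braid orbit, Theorem A applies, but we do not decide when $\mathcal Z$ is empty.

**Example.** If all $\theta_k=\frac12$, then (1) is $\psi''=B\psi$. Prescribe the multipliers $e^{\pm c}$ and $1$ along the periods $1$ and $\tau$, with $c>0$. Then $L(r,s)=c|r|$ and
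$$\mathcal Z=\{2\pi ik/(c+2\pi ij):\ j\in\mathbb Z,\ k\ge1\}.$$
For $\tau_0=i$, $N(R)$ is the number of lattice points in a disc of radius $c\sinh R/2\pi$. The main term in Theorem A is the area of that disc.

**Method.** We construct a 1-form $K\,d\tau$, independent of the marking, whose poles are the points of $\mathcal Z$ and whose residues are all equal. A WKB estimate, uniform in the cusp, expresses $K$ through $L$. The residue theorem then gives the count. The principle that holonomy grows like the square root of a quadratic differential is classical; see [Du] for closed surfaces.

## 2. Painlevé VI and the form $K\,d\tau$

Sections 2.1–2.3 put the known Heun–Painlevé correspondence in the form we need, including resonant exponents.

### 2.1. The linear equation

Put $\nu_0=\theta_0+1$ and $\nu_k=\theta_k$ for $k=1,2,3$. A dot denotes $2\pi i\,d/d\tau$. With the Weierstrass function $\zeta$, set
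$$\eta=2\zeta(\tfrac12),\qquad\zeta_1(z)=\zeta(z)-\eta z,\qquad U(z)=\sum_k\nu_k^2\,\wp(z+\omega_k).$$
Then $\zeta_1(z+1)=\zeta_1(z)$ and $\zeta_1(z+\tau)=\zeta_1(z)-2\pi i$.

For $p\notin\frac12\Lambda$ and $A\in\mathbb C$, consider
$$\psi''=Q\psi.\tag{4}$$
Here $Q$ is the even elliptic function with principal part $(\nu_k^2-\frac14)(z-\omega_k)^{-2}$ at $\omega_k$, with expansion
$$Q(p+\sigma)=\tfrac34\sigma^{-2}-A\sigma^{-1}+A^2+O(\sigma),$$
and with no poles other than the $\omega_k$ and $\pm p$. The constant term $A^2$ is the condition that no logarithm occurs at $p$.

Equation (4) descends to a normal-form equation on the $X$-sphere, with an extra singular point $y=X(p)$ of local monodromy $-I$. By the *monodromy of (4)* we mean that of $\sqrt{X-y}\,w$, where $w$ runs over the solutions on the sphere. It is a representation of $\pi_1(P)$ with local traces $-2\cos\pi\theta_k$. Up to a constant factor, $\sqrt{X-y}$ depends continuously on $y\in\mathbb P^1$ and tends to $1$ as $y\to\infty$.

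We use the following classical facts [IKSY, Ma, CKL1]. The equation
$$\ddot p=\tfrac12U'(p)\tag{5}$$
is Painlevé VI for $y=X(p)$ as a function of $a$. Every local solution $y$ extends meromorphically to $\mathbb H$. Along a solution, with
$$A=\dot p+\tfrac12\zeta_1(2p),\tag{6}$$
the traces of the monodromy of (4) are constant. This last statement is often given for $\nu_k\notin\mathbb Z$; it extends to all parameters by continuity.

For a given solution, call $\tau$ *special* if $p(\tau)\in\frac12\Lambda$, and *regular* otherwise. The special points are isolated.

Write $p\equiv\omega_k+v$ modulo $\Lambda$, and put $H=\dot v^2-U(p)$. Then $A=\dot v+\frac12\zeta_1(2v)$, and
$$\begin{aligned}Q(\omega_k+z)={}&\sum_j(\nu_j^2-\tfrac14)\wp(z+\omega_k+\omega_j)+\tfrac34\big(\wp(z+v)+\wp(z-v)\big)\\&+A\big(\zeta_1(z+v)-\zeta_1(z-v)\big)+H+\tfrac14\big(\wp(2v)-\zeta_1(2v)^2\big).\end{aligned}\tag{7}$$
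To check (7), compare principal parts and the constant term at $z=v$, using $\sum_j\wp(v+\omega_j)=4\wp(2v)$.

### 2.2. Special points

Let $\nu$ be either of $\pm\nu_k$. For small $v$ put $u=v^2$ and write $U(\omega_k+v)=\nu^2/u+V(u,\tau)$, with $V$ holomorphic. Then (5) reads $\ddot v=-\nu^2v^{-3}+vV_u$. Define
$$g=\frac{\dot v}v+\frac\nu{v^2},\qquad x=\frac1g,\qquad J=\dot v^2-\frac{\nu^2}{v^2}=H+V.$$
Direct computation gives
$$u=2\nu x+Jx^2,\qquad v\dot v=\nu+Jx,\qquad\dot x=1-x^2V_u,\qquad\dot J=2(\nu+Jx)V_u.\tag{8}$$
Conversely, a solution $(x,J)$ of the last two equations with $u=2\nu x+Jx^2\not\equiv0$ gives a solution of (5). This is a version of one of Okamoto's charts.

At a special point $\tau_1$ with $p(\tau_1)\equiv\omega_k$, the function $u$ is holomorphic and vanishes, because $u$ is a local coordinate at $X_k$. The identities $\ddot u=2J+2uV_u$ and $\dot u^2=4\nu^2+4uJ$ show that $J$ is holomorphic there and that $\dot u(\tau_1)=\pm2\nu$. We say that $\tau_1$ has *type $(k,\nu)$* if $\dot u(\tau_1)=2\nu$.

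Since $g=(\dot u/2+\nu)/u$, the function $g$ has a pole at $\tau_1$ exactly when the type is $(k,\nu)$. This also holds for $\nu=0$. At such a point, $x=(\tau-\tau_1)/2\pi i+\cdots$.

As $\tau$ tends to a point $\tau_1$ of type $(k,\nu)$, we have $Av\to\nu+\frac14$. Hence (7) tends to
$$\big((\nu-1)^2-\tfrac14\big)\wp(z)+\sum_{j\ne k}(\nu_j^2-\tfrac14)\wp(z+\omega_k+\omega_j)+J(\tau_1)-V(0,\tau_1)-2\nu\eta.\tag{9}$$
This is a Heun potential.

Conversely, every potential of the form (9) with non-scalar local monodromy at $X_k$ is such a limit. Indeed, solve (8) with $x(\tau_1)=0$ and the required value of $J(\tau_1)$. We only need $u\not\equiv0$, which is clear if $\nu\ne0$. If $\nu=0$, then (9) is $\frac34z^{-2}+J(\tau_1)+O(z^2)$ near $0$. Non-scalar monodromy then means $J(\tau_1)\ne0$, so $u=Jx^2\not\equiv0$.

### 2.3. The correspondence

**Proposition 1.** *Let $\rho$ be nondegenerate. For each $\tau$, at most one equation (4) has monodromy $\rho$. Exactly one solution $y$ of Painlevé VI has monodromy $\rho$. The projection $(\tau,B)\mapsto\tau$ is a bijection from $\mathcal Z$ onto its special points of type $(0,\nu_0)$.*

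*Proof.* Fix $\tau$. Let $\sigma$ be the local coordinate $X-X_k$ for $k\ge1$, and $1/X$ for $k=0$. Put $r_k^\pm=(1\pm\nu_k)/2$ for $k\ge1$, and $r_0^\pm=-1\pm\nu_0/2$. When $\nu_k\in\mathbb Z$, order these so that $r_k^+\ge r_k^-$.

Consider multivalued holomorphic vectors $f=(f_1,f_2)$ with monodromy $\rho$. Call $f$ *admissible* if at each $X_k$, in a fixed eigenbasis or suitably normalized Jordan basis of the local monodromy,
$$f=\big(\sigma^{r_k^+}\phi_1,\ \ \sigma^{r_k^-}\phi_2+\iota_k\,\sigma^{r_k^+}\phi_1\log\sigma\big)$$
with $\phi_1,\phi_2$ holomorphic. Here $\iota_k=1$ if $\nu_k\in\mathbb Z$, and $\iota_k=0$ otherwise. By Frobenius' method, an equation (4) with monodromy $\rho$ gives an admissible vector $\sqrt{X-y}\,(w_1,w_2)$.

Admissible vectors are the sections of a rank two bundle on $\mathbb P^1$ of degree $-\sum_k(r_k^++r_k^-)=-1$. By Riemann–Roch there is a nonzero section $f$. Its Wronskian $W(f)$ is single-valued, holomorphic on $\mathbb C$, and $O(X)$ at infinity. It is not identically zero because $\rho$ is irreducible. So it is a nonzero polynomial of degree at most one.

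If $\tilde f$ is another nonzero section, then $\det(f,\tilde f)$ is a section of $\mathcal O(-1)$, hence zero. Thus $\tilde f=Ff$ with $F$ rational. The relation $W(\tilde f)=F^2W(f)$ forces $F$ to be constant. This proves the first assertion, and the uniqueness in the second.

Let $y$ be the zero of $W(f)$, with $y=\infty$ if $W(f)$ is constant. The vector $f/\sqrt{W(f)}$ solves a Fuchsian equation in normal form.

- If $y$ is not one of the $X_k$, this is an equation (4). It provides initial data for (5) through (6).
- If $y=X_k$, the sum of the exponents of $f$ at $X_k$ exceeds $r_k^++r_k^-$ by one. We then have a Heun equation with exponent difference $\nu_k\pm1$ at $X_k$. By §2.2 it is the limit of (4) along a solution of (5).

In both cases we obtain a solution whose monodromy has the character of $\rho$, by constancy and continuity of traces. Since $\rho$ is irreducible, that monodromy is conjugate to $\rho$.

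Finally, (9) with $(k,\nu)=(0,\nu_0)$ is the potential of (1). So each special point of this type gives a point of $\mathcal Z$. By §2.2, each point of $\mathcal Z$ arises in this way from a solution with monodromy $\rho$, and that solution is unique. ∎

### 2.4. The form

From now on $\rho$ is nondegenerate and $p$ is its solution. Define
$$K=\big(A+\zeta(p)-\tfrac12\zeta(2p)\big)^2-U(p)+(2\nu_0-1)\wp(p).\tag{10}$$
This is unchanged under $(p,A)\mapsto(-p,-A)$ and under translation of $p$ by $\Lambda$. Hence $K$ is single-valued and holomorphic at the regular points.

A change of marking $\tilde\tau=(a_1\tau+a_2)/(a_3\tau+a_4)$ in $SL_2(\mathbb Z)$ rescales $z$ by $(a_3\tau+a_4)^{-1}$. It also permutes $\theta_1,\theta_2,\theta_3$ and transports $\rho$ and $\mathcal Z$. By the uniqueness in Proposition 1, the new equation (4) is the rescaled old one. Both $A$ and $\zeta$ have weight one under rescaling, so (10) gives
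$$\tilde K\,d\tilde\tau=K\,d\tau.\tag{11}$$
It is therefore enough to estimate $K$ for $\operatorname{Im}\tau\ge\frac12$, provided that the constants do not depend on $\rho$.

## 3. Uniform estimates

In this section $h=\operatorname{Im}\tau\ge\frac12$, and **all constants depend only on $\theta$**. Distinct points of $\frac12\Lambda$ are at least $\frac14$ apart.

We write $p\equiv\omega_k+v$ with $|v|=\operatorname{dist}(p,\frac12\Lambda)$. Then $|v|\le h$ and $\operatorname{dist}(2v,\Lambda)=2|v|$. With this choice put
$$M=\max(1,|H|^{1/2}),\qquad\Sigma=\tfrac12\Lambda\cup(p+\Lambda)\cup(-p+\Lambda).$$
We say that $\tau$ is *in the chart* if $k=0$ and $|v|\le\frac1{20}$. There we use $g,x,J$ with $\nu=\nu_0$.

We need standard bounds for the elliptic functions. They follow from the boundedness of $\eta$ and the series
$$\zeta_1(z)=\pi\cot\pi z+\pi\sum_{j\ge1}\big(\cot\pi(z+j\tau)+\cot\pi(z-j\tau)\big).$$
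If $0<\delta\le1$ and $\operatorname{dist}(z,\Lambda)\ge\delta$, then
$$|\wp(z)|+|\zeta_1'(z)|\le C\delta^{-2},\qquad\text{and}\qquad|\zeta_1(z)|\le C\delta^{-1}\ \text{ if }|\operatorname{Im}z|\le3h.\tag{12}$$
These bounds hold even for $h\ge\frac14$. In that range $V$ and $V_u$ are bounded for $|v|\le\frac1{20}$, by the maximum principle and Cauchy's estimate.

**Lemma 2.** *At a regular point, for $0<\delta\le1$,*
$$|Q(z)-H|\le C(M\delta^{-1}+\delta^{-2})\qquad\text{whenever }\operatorname{dist}(z,\Sigma)\ge\delta.\tag{13}$$
*Moreover,*
$$K=H+2g+O(M)\ \text{ in the chart},\qquad K=H+O(M)\ \text{ elsewhere}.\tag{14}$$

*Proof.* Put $d=\min(1,|v|)$. By (12), $|U(p)|\le Cd^{-2}$. Hence $|\dot v|$ and $|A|$ are at most $M+C/d$.

Consider the elliptic function $D(z)=\zeta_1(z+v)-\zeta_1(z-v)$ at distance at least $\delta$ from $\Lambda$ and from $\pm v+\Lambda$. By (12), $|D|\le C/\delta$. Also $|D|\le Cd/\delta^2$. For $|v|\le\delta/2$ this follows from the bound on $\zeta_1'$, and otherwise from the previous bound. Thus $|AD|\le C(M/\delta+\delta^{-2})$.

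The last term of (7) is bounded, since its singularity at $v=0$ is removable. The remaining terms other than $H$ are $O(\delta^{-2})$. This proves (13).

Next, $K=(\dot v+b)^2-U(p)+(2\nu_0-1)\wp(p)$, where $b=\zeta_1(v)$ if $k=0$, and $b=\zeta_1(\omega_k+v)-\zeta_1(\omega_k)$ otherwise. Outside the chart, $|b|\le Cd$ and $|\wp(p)|\le C$, so $K=H+O(M)$. In the chart, $b=v^{-1}+O(v)$, so
$$K=H+\frac{2\dot v}v+\frac{2\nu_0}{v^2}+O(1+|v\dot v|)=H+2g+O(M).\qquad∎$$

Near a special point, $H=J-V$ is bounded. So (11), (14), §2.2 and Proposition 1 give the following fact.

> The form $K\,d\tau$ is meromorphic on $\mathbb H$. Its poles are exactly the points of $\mathcal Z$. They are simple, with residue $4\pi i$.

Define $L_\tau(r+s\tau)=L(r,s)$ and $m=m(\tau)=1+\max_{|e|=1}L_\tau(e)$.

**Lemma 3.** *At a regular point, $M\le Cm$. For every $e\in\mathbb C$ with $|e|=1$,*
$$\operatorname{Re}(He^2)=L_\tau(e)^2-L_\tau(ie)^2+O(m).\tag{15}$$

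*Proof.* Let $\lambda=\sqrt H$ if $|H|\ge1$, and $\lambda=1$ otherwise. Then $|\lambda|=M$, and (13) holds with $\lambda^2$ in place of $H$. We first prove
$$L_\tau(e)^2=(\operatorname{Re}\lambda e)^2+O(M).\tag{16}$$
Let $n$ be primitive, $\Omega=n_1+n_2\tau$ and $e=\Omega/|\Omega|$. By the definition of $L$, it suffices to prove (16) for such $e$ with $\ell(n)/|\Omega|$ in place of $L_\tau(e)$. Choose the sign of $\lambda$ so that $\kappa=\operatorname{Re}\lambda e\ge0$, and put
$$\epsilon=\max(\kappa/M,\ M^{-1/2})\le1.$$

*The path.* There is a path $z(t)=z_0+e(t+if(t))$ that represents $\gamma_n$ and stays at distance at least $c\epsilon$ from $\Sigma$. Here $f$ is real and $|\Omega|$-periodic, and $|f'|\le\epsilon/2$.

To construct it, start with a line missing $\Sigma$. Treat the sets $\frac12\Lambda$, $p+\Lambda$, $-p+\Lambda$ in turn, with $\delta=c_0\epsilon$, $c_0\epsilon/10$, $c_0\epsilon/100$ respectively. Each set is $\frac14$-separated and $\Omega$-periodic. For each of its points within $2\delta$ of the graph, measured along $ie$, add to $f$ a bump of height $4\delta$ and width $\frac1{10}$ that moves the graph away from the point.

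For small $c_0$ these bumps are disjoint, change the slope by $O(\delta)$, and cross no point of the current set. That set is then at distance at least $\delta$ from the graph. The later steps move the graph by less than $\delta/2$ in total. In particular no point of $\frac12\Lambda$ is ever crossed.

*The system.* The functions $\psi_\pm=\psi\pm\psi'/\lambda$ satisfy
$$\psi_\pm'=\pm\lambda\psi_\pm\pm E\,(\psi_++\psi_-),\qquad E=\frac{Q-\lambda^2}{2\lambda}.$$
On the path, $|E|\le C/\epsilon$ by (13), and $|\operatorname{Re}(\lambda z'(t))-\kappa|\le\epsilon M/2$. The transfer matrix over one period has the eigenvalues of $\pm\rho(\gamma_n)$. Let $C_1\ge1$ be a large constant.

Suppose first that $\kappa^2>C_1M$. Then $\epsilon=\kappa/M$, $\operatorname{Re}(\lambda z')\ge\kappa/2$, and $|E|\le CM/\kappa\le C\kappa/C_1$. The ratio $w=\psi_-/\psi_+$ satisfies
$$\frac{dw}{dt}=-z'(t)\big(2\lambda w+E(1+w)^2\big).$$
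For large $C_1$ this vector field points inward on $|w|=1$. So the period map sends the closed unit disc into itself and has a fixed point there.

The corresponding solution has multiplier $\exp\int(\lambda+E(1+w))\,dz$. The logarithm of its modulus is $|\Omega|(\kappa+O(M/\kappa))$. This is positive, so it equals $\ell(n)$. Squaring gives $\ell(n)^2/|\Omega|^2=\kappa^2+O(M)$.

Suppose instead that $\kappa^2\le C_1M$. Gronwall's inequality gives
$$\ell(n)/|\Omega|\le\kappa+\epsilon M/2+C/\epsilon=O(\sqrt M).$$
So both $\ell(n)^2/|\Omega|^2$ and $\kappa^2$ are $O(M)$. This proves (16).

Adding (16) for $e$ and $ie$ gives $M^2\le2m^2+CM$, hence $M\le Cm$. Subtracting gives (15). ∎

**Lemma 4.** *There is $\kappa_0>0$ such that the following holds for $0<\kappa\le\kappa_0$. Suppose that $\tau_1$ is in the chart and $|x(\tau_1)|\le\kappa/m(\tau_1)$. Then the disc $|\tau-\tau_1|\le4\pi\kappa/m(\tau_1)$ contains exactly one point $\tau_*$ of $\mathcal Z$. On this disc, $|v|\le\frac1{20}$ and*
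$$2g=\frac{4\pi i}{\tau-\tau_*}+O(1).$$

*Proof.* Write $m=m(\tau_1)$. Lemma 3 gives $|J(\tau_1)|\le C_0m^2$, by continuity if $\tau_1$ is special. In the region $|x|\le5\kappa/m$, $|J|\le2C_0m^2$, the equations (8) give
$$|u|\le C\kappa,\qquad\dot x=1+O(\kappa^2),\qquad|\dot J|\le Cm.$$
On the disc, $|\tau-\tau_1|/2\pi\le2\kappa/m$. So for small $\kappa_0$, along each radius $x$ changes by at most $3\kappa/m$ and $J$ by at most $C\kappa$. The solution therefore stays in the region throughout the disc, and $|v|\le\frac1{20}$.

Since $\operatorname{Re}\dot x>0$ on a convex set, $x$ is injective. By Rouché's theorem it has a zero $\tau_*$. The points of $\mathcal Z$ in the disc are exactly the zeros of $x$. Finally, $\dot x=1+O(x^2)$ gives $x=t+O(t^3)$ with $t=(\tau-\tau_*)/2\pi i$. ∎

## 4. Proof of Theorem A, parts 1 and 2

Constants may now also depend on $\tau_0$. For $\tau\in\mathbb H$ define
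$$Y(\tau)=\max_{n\in\mathbb Z^2\setminus0}|n|_\tau^{-2},\qquad S(\tau)=\max_{|\xi|_\tau=1}L(\xi),\qquad\mu=Y+\sqrt Y\,S.$$
These quantities do not depend on the marking, and $Y\ge\sqrt3/2$. For $h=\operatorname{Im}\tau\ge\frac12$ we have $h\le Y\le4h$, so $\mu$ is comparable to $hm$.

For $\xi=(r,s)\ne0$, the function $\log|\xi|_\tau^2$ is a Busemann function for the boundary point $-r/s$. Hence $\log\mu$ is 1-Lipschitz in the hyperbolic metric. Also, at the point $(R,\varphi)$ the vectors
$$e^{R/2}\xi_\varphi,\qquad e^{-R/2}\xi_{\varphi+\pi}\tag{17}$$
are orthonormal for $|\cdot|_\tau$. In particular $Y\le Ce^R$ and $S\le L_*e^{R/2}$.

**Step 1: removing the poles.** Enumerate $\mathcal Z=\{\tau_j\}$. By (11) we may move any given point into the standard fundamental domain of $SL_2(\mathbb Z)$. Lemma 4, applied at $\tau_j$, shows that all other points of $\mathcal Z$ are at hyperbolic distance at least $c/\mu(\tau_j)$ from $\tau_j$.

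Let $D_j$ be the hyperbolic disc with centre $\tau_j$ and radius $\epsilon_0/\mu(\tau_j)$. We fix $\epsilon_0$ so small that the discs with doubled radii are disjoint, and that $D_j$ lies in the disc of Lemma 4 with $\kappa=\kappa_0$ whenever $\operatorname{Im}\tau_j\ge\frac12$. Put
$$\beta=K\,d\tau-4\pi i\sum_j\mathbf 1_{D_j}\,d\log\frac{\tau-\tau_j}{\tau-\bar\tau_j}.$$
This form is locally bounded and independent of the marking.

We claim that at a regular point $\tau$ of the fundamental domain,
$$\beta=(H+O(m))\,d\tau.\tag{18}$$
If $\tau\in D_j$, this follows from (14) and Lemma 4 applied at $\tau_j$. If $\tau$ lies in no $D_j$ and is outside the chart, it follows from (14).

Suppose finally that $\tau$ lies in no $D_j$ but is in the chart. Then $|x|>\kappa/m$ for a small constant $\kappa$ depending on $\epsilon_0$. Otherwise Lemma 4 would produce a point $\tau_j$ with $\tau\in D_j$. Thus $g=O(m)$, and (14) again gives (18).

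A hyperbolic unit tangent vector at $\tau$ can be written as $\mathbf t=-he^2$ with $|e|=1$. Let $\xi$ and $\xi^\perp$ be the vectors $(r,s)$ with $r+s\tau=\sqrt h\,e$ and $r+s\tau=i\sqrt h\,e$ respectively. They are orthonormal for $|\cdot|_\tau$. By (15) and (18),
$$-\operatorname{Re}\beta(\mathbf t)=L(\xi)^2-L(\xi^\perp)^2+O(\mu).\tag{19}$$

We have $\partial_\tau\log|\xi|_\tau^2=-\bar e^2/(2ih)$. So $\log|\xi|_\tau^2$ has derivative $-1$ in the direction $-i\mathbf t$. In other words, $\xi=(r,s)$ is the unit vector for which the geodesic with direction $-i\mathbf t$ ends at $-r/s$. This description is invariant, so (19) holds at every regular point of $\mathbb H$.

**Step 2: the residue theorem.** Let $G$ be the disc of radius $R$, or its sector over $I$. If $\partial G$ meets $\mathcal Z$, indent it by arcs whose radii tend to zero.

Suppose that $D_j$ meets $\partial G$. With at most one exception, the doubled disc then contains a piece of $\partial G$ of length at least $\epsilon_0/\mu(\tau_j)$. So the number of such $j$ is $O(1+\int_{\partial G}\mu\,ds)$.

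The boundary $\partial G$ consists of at most three circular arcs. Hence the total variation of $\arg\frac{\tau-\tau_j}{\tau-\bar\tau_j}$ on $\partial G\cap D_j$ is bounded by an absolute constant. Since $\oint_{\partial G}K\,d\tau=-8\pi^2\,\#(\mathcal Z\cap G)$, we obtain
$$8\pi^2\,\#(\mathcal Z\cap G)=-\operatorname{Re}\oint_{\partial G}\beta+O\Big(1+\int_{\partial G}\mu\,ds\Big).\tag{20}$$

On the circle of radius $R$, we have $ds=\sinh R\,d\varphi$, and $-i\mathbf t$ is the outward normal. So $\xi$ and $\xi^\perp$ are the vectors (17), up to sign. By (19), the circular part of $\partial G$ contributes
$$\sinh R\int_I\big(e^RL(\xi_\varphi)^2-e^{-R}L(\xi_{\varphi+\pi})^2\big)\,d\varphi+O\Big(\int\mu\,ds\Big)\tag{21}$$
to the right side of (20). The radial sides of a sector contribute $O(\int(S^2+\mu)\,ds)=O((1+L_*^2)e^R)$.

**Step 3: the cusps.** We show that on the circle of radius $R$,
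$$\operatorname{meas}\{\varphi:Y\ge T\}\le C/T.\tag{22}$$
Write a nonzero lattice vector as $n=b_1\xi_\varphi+b_2\xi_{\varphi+\pi}$. Then $|n|_\tau^2=e^{-R}b_1^2+e^Rb_2^2$. If this is at most $1/T$, then
$$|n|_{\tau_0}\le e^{R/2}T^{-1/2}\qquad\text{and}\qquad|b_2|\le e^{-R/2}T^{-1/2}.$$
The vector $\xi_\varphi$ turns with angular speed $\frac12$. So for fixed $n$, the second inequality confines $\varphi$ to a set of measure $O(e^{-R/2}T^{-1/2}/|n|_{\tau_0})$. Summing over the $n$ allowed by the first inequality gives (22).

Together with $Y\le Ce^R$, (22) gives $\int\sqrt Y\,d\varphi=O(1)$ and $\int Y\,d\varphi=O(1+R)$. Therefore, on the circle,
$$\int\mu\,ds=O\big((1+R)e^R+L_*e^{3R/2}\big).$$
For the full circle, the main term of (21) is $2\sinh^2R\int_0^{2\pi}L(\xi_\varphi)^2d\varphi$. Parts 1 and 2 now follow from (20). ∎

## 5. Proof of Theorem A, part 3

If $\rho$ is bounded, then $\ell$ is bounded and $L\equiv0$. Assume that $\rho$ is unbounded, and let $\mathcal C=-\mathcal C$ be a nonempty open cone in $\mathbb R^2$. It suffices to find an open subcone on which $L>0$.

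*The traces are unbounded on $\mathcal C$.* Suppose instead that $|t|\le T_0$ on $\mathcal C$. Choose a basis $n,n'$ of $\mathbb Z^2$ with $n\in\mathcal C$. The sequence
$$\chi_k=\big(t(n'+2kn),\ t(n'+(2k+1)n)\big),\qquad k\in\mathbb Z,$$
is bounded, because its arguments lie in $\mathcal C$ for large $|k|$. By (3) it is an orbit of an invertible affine map of $\mathbb C^2$. A bounded two-sided orbit of such a map is a finite sum of geometric sequences with ratios of modulus one. Hence $\chi_k\to\chi_0$ along some sequence $k\to\infty$.

Take coprime integers $i,j$ with $j\ne0$. By (3), $t(in+j(n'+2kn))$ is a polynomial in $\chi_k$ whose coefficients do not depend on $k$. For large $k$ its argument lies in $\mathcal C$. Passing to the limit gives $|t(in+jn')|\le T_0$. So $\rho$ is bounded, a contradiction.

*Large traces propagate.* This step is the Fibonacci growth argument of Bowditch [Bo]; see also [MPT]. Let $T\ge8$ bound all the $|c_i|$. Call a basis $(n,n')$ *good* if
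$$|t(n)|\ge T,\qquad|t(n')|\ge T,\qquad|t(n+n')|\ge\tfrac14|t(n)t(n')|.$$
Choose $n\in\mathcal C$ with $|t(n)|$ sufficiently large. By (2), $n$ belongs to a basis $(n,n')$ with $|t(n')|\ge T$. By (3), one of $(n,n')$ and $(n,-n')$ is good. We may assume it is the first.

For a good basis, $|t(n+n')|\ge|t(n')|\ge T$. So (3) gives
$$|t(2n+n')|\ge(|t(n)|-2)\,|t(n+n')|\ge\tfrac14|t(n)\,t(n+n')|.$$
Thus $(n,n+n')$ is good, and by symmetry so is $(n+n',n')$. Induction along the Stern–Brocot tree gives $|t(in+jn')|\ge4\cdot2^{i+j}$ for all coprime $i,j\ge0$.

Hence $\ell(in+jn')\ge(i+j)\log2$, and $L>0$ on the open cone spanned by $n$ and $n'$. This cone meets $\mathcal C$, since $n\in\mathcal C$. ∎

## 6. Proof of Theorem B

If $\rho$ is unbounded, $\mathcal Z$ is infinite by Theorem A. So assume that the braid orbit is bounded and infinite.

Let $\mathcal S$ be the cubic surface (2), and let $\Phi_\theta:\mathbb H\times\mathbb C\to\mathcal S$ be the holomorphic monodromy map of (1). An irreducible representation is determined by its character, so $\mathcal Z=\Phi_\theta^{-1}(\chi)$.

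Let $\mathcal W$ be the group generated by the sign changes of the $\theta_k$ and by
$$\theta\mapsto\theta-\tfrac12\Big(\sum_k\theta_k\Big)(1,1,1,1).$$
This is the Weyl group of type $D_4$ whose roots are $(\pm1,\pm1,\pm1,\pm1)$ and the permutations of $(\pm2,0,0,0)$. It preserves $\Pi$, which is defined by $\langle\theta,\mathbf r\rangle\le2$ for all roots $\mathbf r$.

We use four published results.

**(a)** [Ta, Theorems 3.4 and 6.1]. The Euler transformation of Kazakov and Slavyanov realizes the displayed reflection on equation (1). It leaves $\tau$, $B$ and the traces along the periods unchanged. Thus $\Phi_{w\theta}=\Phi_\theta$ for $w\in\mathcal W$. Both sides are analytic in $\theta$, so there are no exceptional parameters.

**(b)** [LT, Proposition 10]. If $\theta$ and $\theta^*$ give the same coefficients $c_i$, they are related by the affine Weyl group of type $D_4$. That is, $\theta^*=w\theta+\mathbf k$, where $w\in\mathcal W$ and $\mathbf k\in\mathbb Z^4$ has all entries of the same parity.

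**(c)** [CL, Theorem C]. If $\chi$ has a bounded infinite orbit, then $\mathcal S$ is real, and $\chi$ is the character of an $SU(2)$ representation for some choice of local traces giving the same $c_i$. The smooth part of $\mathcal S(\mathbb R)$ has a unique bounded component $\mathcal S^\circ$. The orbit of $\chi$ under the level two subgroup $\Gamma^*$ of $PGL_2(\mathbb Z)$ is contained and dense in $\mathcal S^\circ$.

**(d)** [MP, Theorem C]. Suppose that all $\theta_k>0$, that $\sum_k\theta_k>2$, and that
$$\sum_k|\theta_k-1-j_k|>1\qquad\text{for every }(j_k)\in\mathbb Z^4\text{ with odd sum}.\tag{23}$$
Then some sphere carries a metric of curvature one with four cone points of angles $2\pi\theta_k$ and non-coaxial holonomy.

**Reduction to $SU(2)$.** A translation $\mathbf k$ as in (b) either preserves all four local traces or negates them all. Negating the four local monodromies does not change $\chi$. So by (a)–(c) we may replace $\theta$ by some $w\theta$ and assume that $\rho$ takes values in $SU(2)$.

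The new $\rho$ is still nondegenerate, because its orbit is infinite. Hence the $\theta_k$ are real and not integers. We may take them positive.

**Inequality (23) holds.** Let $U_k$ be the local monodromies, with product $I$. They have eigenvalues $e^{\pm i\pi(\theta_k-1)}$. For $(j_k)$ with odd sum, the matrices $(-1)^{j_k}U_k$ have product $-I$.

Regard $SU(2)$ as the unit 3-sphere. The partial products are the vertices of a broken geodesic from $I$ to $-I$ of length at most $\pi\sum_k|\theta_k-1-j_k|$. Its length is at least $\pi$. Equality would make it a single geodesic through $I$, and then the $U_k$ would commute. This is impossible, so (23) holds.

If $\theta_0>1$, then (23) with $(j_k)=(0,-1,-1,-1)$ gives $\sum_k\theta_k>2$. The same applies to the other indices. So in the present situation,
$$\theta\notin\Pi\iff\sum_k\theta_k>2.$$

**If $\mathcal Z\ne\emptyset$, then $\theta\notin\Pi$.** Take a Heun equation with monodromy $\rho$. The ratio of two suitable solutions pulls back the round metric to a metric of curvature one with cone angles $2\pi\theta_k$. By Gauss–Bonnet its area is $2\pi(\sum_k\theta_k-2)$, which must be positive.

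**If $\theta\notin\Pi$, then $\mathcal Z$ is infinite.** Take the metric given by (d). The Schwarzian derivative of its developing map defines an equation (1), with parameters $(\tau_1,B_1)$, whose monodromy is irreducible and unitary. Since no $\theta_k$ is an integer, this monodromy is nondegenerate. So $\chi'=\Phi_\theta(\tau_1,B_1)$ is a smooth real point of $\mathcal S$.

An irreducible representation with real character preserves a nondegenerate Hermitian form, unique up to scale. Whether this form is definite is locally constant in the character. Thus the component of $\chi'$ in the smooth real locus consists of $SU(2)$ characters. It is therefore bounded, and $\chi'\in\mathcal S^\circ$.

By Proposition 1, $(\tau_1,B_1)$ is isolated in its fibre. A holomorphic map between smooth surfaces is open near such a point. So $\Phi_\theta$ maps a small relatively compact neighbourhood of $(\tau_1,B_1)$ onto a neighbourhood of $\chi'$. By (c), this image contains infinitely many points of $\Gamma^*\chi$.

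Over $\mathcal S(\mathbb R)$, the map $\Phi_\theta$ is $\Gamma^*$-equivariant. The subgroup $\Gamma(2)$ acts by change of marking. The reflection $(r,s)\mapsto(r,-s)$ acts by $(\tau,B)\mapsto(-\bar\tau,\bar B)$, because $\theta$ is real.

Transporting the preimages just found gives points of $\Phi_\theta^{-1}(\chi)=\mathcal Z$. Infinitely many of them are distinct, since $\Gamma^*$ acts properly discontinuously on $\mathbb H$. ∎

## 7. Proof of Corollary C

Let $\rho$ be the monodromy of $y$. Each pole of $y$ has type $(0,\nu_0)$ or $(0,-\nu_0)$. Equations (4)–(6) depend only on $\nu_0^2$, so Proposition 1 applies with either sign. The set of poles is therefore
$$\mathcal Z(\theta^+,\rho)\cup\mathcal Z(\theta^-,\rho),\qquad\theta^\pm=(\pm\nu_0-1,\nu_1,\nu_2,\nu_3).$$
By (8), if $\nu_0\ne0$ the two sets are disjoint and the poles are simple. If $\nu_0=0$ the two sets coincide and the poles are double. In both cases Theorem A gives the stated count.

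By Theorem B, both sets are empty exactly when $\rho$ is bounded and $\theta^+,\theta^-\in\Pi$. Otherwise one of them is infinite. The inequalities $|\pm\nu_0-1|\le1$ force $\nu_0=0$. The remaining condition is that $\nu_1,\nu_2,\nu_3$ are real with $|\nu_1|+|\nu_2|+|\nu_3|\le1$. ∎
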